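\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^{n+1}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}

\title[Unit density flow with critical forcing]{Existence of unit density mean curvature flow\\ with critical forcing}
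\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $E\subset\Rn$, $n\geq1$, be a set of finite volume and finite perimeter, and let $u$ be a vector field in a scale-invariant class, for instance a critical Sobolev space. It is proved that $E$ can be moved for all time by mean curvature plus $u$ in such a way that the reduced boundaries, counted with multiplicity one, form a Brakke flow. The flows can be chosen so that they preserve inclusion and satisfy the semigroup law, although the equation has neither uniqueness nor an avoidance principle. For three or more phases, the hidden area can be kept below any given positive number.
\end{abstract}
\maketitle

\section{Introduction}

We consider hypersurfaces $\Gamma(t)\subset\Rn$ which move by
\begin{equation}\label{prob}
v=h+u^\perp,
\end{equation}
where $v$ is the normal velocity, $h$ is the mean curvature vector and $u^\perp$ is the normal part of a given vector field of low regularity. Global weak solutions of \eqref{prob} usually consist of two objects: moving sets $E(t)$, and varifolds $V_t$ which satisfy \eqref{prob} in the sense of Brakke \cite{Brakke} and whose weights dominate the perimeter measures of the sets. The excess of $\|V_t\|$ over the perimeter measure is called the hidden boundary. The question addressed here is whether there is a solution without hidden boundary when $u$ is as rough as the parabolic scaling allows.

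Our starting point is the theorem of Liu and Tonegawa \cite[Theorem 2.3]{LT}. For $n=1$ and
\begin{equation}\label{LTclass}
u\in L^\infty_{loc}([0,\infty);L^2(\R^2))\cap L^2_{loc}([0,\infty);W^{1,2}(\R^2)),
\end{equation}
they construct a global multi-phase Brakke flow. It agrees with the boundary of the phases under the additional hypothesis that it has unit density. This hypothesis can fail for their flow, even with two phases and a smooth initial datum (Section \ref{final}). They also ask whether there is a critical existence theorem for $n>1$.

The main result of this paper removes the unit density hypothesis for two phases, in every dimension. It applies in particular to
\begin{equation}\label{sob}
u\in L^q_{loc}([0,\infty);W^{1,p}(\Rn)),\qquad \frac{n+1}p+\frac2q=2,\quad \frac{n+1}2<p<\infty,\quad p\geq\frac43.
\end{equation}
Every set $E$ of finite volume and finite perimeter $P(E)$ has an evolution $E(t)$, continuous in $L^1$, such that the reduced boundaries $\partial^*E(t)$ \emph{with multiplicity one} form a Brakke solution of \eqref{prob} for all time, and
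\[
P(E(T))\leq P(E)\exp\Big(C\int_0^T\|\nabla u(\cdot,t)\|_{L^p}^q\,dt\Big).
\]
The same sets form a BV solution in the sense of Luckhaus and Sturzenhecker \cite{LS}. Moreover, the evolutions preserve inclusion and satisfy the semigroup law. The choice $p=n+1$, $q=2$ is the one proposed in \cite[Section 6]{LT}, and for $n=1$ the first condition in \eqref{LTclass} is not needed. The theorem also covers $u\in L^2_{loc}([0,\infty);C_0(\Rn))$, for which no derivative is assumed.

We next describe the closest earlier work. For subcritical Sobolev fields, Brakke solutions were constructed by Liu, Sato and Tonegawa \cite{LST} and by Takasao and Tonegawa \cite{TT}. In \cite{TT}, unit density is obtained for a short time from a $C^1$ initial surface. Tashiro \cite{Tashiro} proved that the planar flows of \cite{LT} satisfy the volume change formula, with the hidden boundary still allowed. For $u=0$, unit density holds for almost every level set of a level set flow by Evans and Spruck \cite{ES}, and under a non-fattening condition by Ilmanen \cite{Ilmanen}. Kr\"amer, Laux and Takasao \cite{KLT} study generic level sets for a class of rough gradient forcings. De Gennaro and Stuvard \cite{DS} showed, for $u=0$ and $n\leq6$, that flat flows are carried by integral Brakke flows, which have unit density if the initial entropy is less than two. The level set arguments rest on a comparison principle for the equation. Under \eqref{sob} there is no such principle: disjoint classical solutions may collide and stay together, and one circle may have several evolutions.

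The proof has two parts. The first is an estimate at a fixed time. For every integral varifold $V$ of finite mass, with $p$ and $q$ as in \eqref{sob},
\[
\Big|\int h\cdot w\,d\|V\|\Big|\leq C\|\nabla w\|_{L^p}\,\|V\|(\Rn)^{\frac1q}\Big(\int|h|^2\,d\|V\|\Big)^{1-\frac1q}.
\]
This replaces the one-dimensional density estimate of \cite{LT}. It needs no bound on density ratios, so it survives when the approximate flows are modified and restarted.

The second part removes the hidden boundary. Brakke's inequality allows one to discard it at a given time and to start again. However, the restarted flow has different phases, and a limit of more and more frequent restarts may again have a hidden boundary. This difficulty disappears if restarting does not change the phases, that is, if there is a semigroup whose state is the set alone. Selection procedures such as that of \cite{BFH} keep the energy as a second state variable and do not give this. We use instead the comparison principle for the \emph{smoothed} forcing to build a class of limit flows which has a greatest element for each initial set. A minimality argument in the spirit of Tarski's fixed point theorem \cite{Tarski} then produces the semigroup.

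Section \ref{notation} contains the statements, and Section \ref{apriori} the a priori estimates. Section \ref{regular} treats flows with smooth forcing and their restarts. The theorems are proved in Section \ref{proofs}. Section \ref{final} gives an example and states what is left open.

\section{Notation and main theorem}\label{notation}

\subsection{Notation}
Balls $B_r(x)$ are open, $\nabla$ is the gradient in space, and $\|\phi\|_{C^1}:=\sup(|\phi|+|\nabla\phi|)$. A plane $S\in\mathbf G(n+1,n)$ is identified with the orthogonal projection onto it. We write $\mathbf{var}(\Gamma,1)$ for the unit density varifold of a rectifiable set $\Gamma$, and $M(V):=\|V\|(\Rn)$ for the mass of a varifold.

Let $\mathbf W$ be the set of integral $n$-varifolds of finite mass which have a generalized mean curvature $h$ with
\[
H(V):=\int|h|^2\,d\|V\|<\infty.
\]
For $V\in\mathbf W$ and every vector field $g\in C^1$ with $\|g\|_{C^1}<\infty$,
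\begin{equation}\label{fv}
\int S\cdot\nabla g\,dV=-\int h\cdot g\,d\|V\|.
\end{equation}
Also $h=h^\perp$ holds $\|V\|$-a.e.\ by \cite[Chapter 5]{Brakke}, where $\perp$ is the projection to the normal line.

For a set $E$ of finite perimeter, $\nu_E$ is the outer normal, $P(E;\phi):=\int_{\partial^*E}\phi\,d\cH^n$ and $P(E):=P(E;1)$. Let $\cP$ be the class of sets of finite volume and finite perimeter, modulo null sets. We put $d\gamma:=e^{-|x|}dx$ and give $\cP$ the metric $\gamma(E\triangle F)$, which induces convergence in $L^1_{loc}$. By the isoperimetric inequality and the compactness theorem in $BV$, the sets $\{E\in\cP:P(E)\leq a\}$ are compact.

A \emph{partition} $\cE=(E_1,\dots,E_N)$ consists of sets of finite perimeter which are disjoint and cover $\Rn$ up to null sets. We put
\[
\|\partial\cE\|:=\frac12\sum_{i=1}^N\|\nabla\chi_{E_i}\|=\cH^n\lfloor_{\cup_i\partial^*E_i}.
\]

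\subsection{The class of forcing terms}
Throughout the paper we fix
\[
1<q<\infty\quad(q\leq4\text{ if }n=1),\qquad \alpha:=1-\frac2q\in(-1,1),
\]
and $C$ denotes constants depending only on $n$ and $q$. Let $\cM$ be the set of Radon measures $\lambda$ on $\Rn$ with $\lambda(B_r(x))\leq r^n$ for all balls. For a locally integrable Borel vector field $w$, let $(w)_{x,r}$ be its Lebesgue mean over $B_r(x)$, and define
\begin{gather*}
[w]:=\sup_{x\in\Rn,\ r>0,\ \lambda\in\cM}r^\alpha\Big(r^{-n}\int_{B_r(x)}|w-(w)_{x,r}|^2\,d\lambda\Big)^{\frac12},\\
\|w\|_*:=[w]+\sup_x|(w)_{x,1}|.
\end{gather*}
For $\alpha=0$, this is a variant of the mean oscillation with respect to Hausdorff content studied in \cite{CS}. The integral $\int[u(\cdot,t)]^q\,dt$ is invariant under $u\mapsto a\,u(ax,a^2t)$, so the following assumption is critical.

\begin{assumption}\label{as}
The vector field $u$ is Borel on $\Rn\times[0,\infty)$. There are $u^{(m)}\in C_c^\infty(\Rn\times[0,\infty);\Rn)$ and functions $f_m\to0$ in $L^q_{loc}([0,\infty))$ such that $\|u(\cdot,t)-u^{(m)}(\cdot,t)\|_*\leq f_m(t)$ for a.e.\ $t$.
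\end{assumption}

\begin{proposition}\label{examples}
Let $p=(n+1)/(1+\alpha)$. The precise representative of $w\in W^{1,p}(\Rn)$ satisfies $[w]\leq C\|\nabla w\|_{L^p}$. Assumption \ref{as} holds for the precise representative of every field in \eqref{sob}. With $q=2$, it holds for every $u\in L^2_{loc}([0,\infty);C_0(\Rn))$.
\end{proposition}

Here $C_0$ is the space of continuous fields vanishing at infinity. Subcritical fields with $p$ as in \eqref{sob} are included, since they have a larger time exponent. We abbreviate $[u(\cdot,t)]$ and $\|u(\cdot,t)\|_*$ to $[u]$ and $\|u\|_*$. These functions of $t$ are limits in $L^q_{loc}$ of continuous functions.

\subsection{Weak formulation of the motion law}
For $V\in\mathbf W$, put
\[
\cB(V,\phi,w):=\int(\nabla\phi-\phi h)\cdot(h+w^\perp)\,d\|V\|.
\]

\begin{definition}\label{sol}
A measurable family $(V_t,\cE(t))_{t\geq s}$ of $n$-varifolds and partitions is a \emph{solution} with forcing $u$ if the following hold.
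\begin{itemize}
\item[(a)] $V_t\in\mathbf W$ for a.e.\ $t$. On bounded intervals, $M(V_t)$ is bounded and $H(V_t)$ is integrable.
\item[(b)] $\|\partial\cE(t)\|\leq\|V_t\|$ for all $t\geq s$.
\item[(c)] For $s\leq t_1<t_2$ and $0\leq\phi\in C_c^1(\Rn\times[s,\infty))$,
\begin{equation}\label{bra}
\|V_t\|(\phi(\cdot,t))\Big|_{t=t_1}^{t_2}\leq\int_{t_1}^{t_2}\big(\cB(V_t,\phi,u)+\|V_t\|(\partial_t\phi)\big)\,dt.
\end{equation}
\item[(d)] For $s\leq t_1<t_2$, $\phi\in C_c^1(\Rn\times[s,\infty))$ and each phase $E(t)=E_i(t)$,
\begin{equation}\label{vol}
\int_{E(t)}\phi\,dx\Big|_{t=t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\int_{E(t)}\partial_t\phi\,dx+\int_{\partial^*E(t)}\phi\,(h+u)\cdot\nu_{E(t)}\,d\cH^n\Big)dt.
\end{equation}
\end{itemize}
It is an \emph{$\varepsilon$-solution} if (a) and (b) hold, \eqref{bra} holds with $\varepsilon\|\phi\|_{C^1}$ added on the right, and \eqref{vol} holds up to an error of at most $\varepsilon\sup e^{|x|}|\phi|$.
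\end{definition}

By (a) and Proposition \ref{force} below, $u(\cdot,t)\in L^2(\|V_t\|)$ for a.e.\ $t$, and the functions of $t$ integrated in \eqref{bra} and \eqref{vol} are integrable.

\subsection{Main results}

\begin{theorem}\label{main}
Let $n\geq1$ and let $u$ satisfy Assumption \ref{as}. There are maps $\Phi_{s,t}:\cP\to\cP$, $0\leq s\leq t<\infty$, with the following properties.

\noindent Properties of the maps:
\begin{itemize}
\item[(S1)] $\Phi_{s,s}$ is the identity, and $\Phi_{s,t}\circ\Phi_{r,s}=\Phi_{r,t}$ for $r\leq s\leq t$.
\item[(S2)] If $E\subset F$, then $\Phi_{s,t}(E)\subset\Phi_{s,t}(F)$.
\end{itemize}
For any $s\geq0$ and $E\in\cP$, put
\[
E(t):=\Phi_{s,t}(E),\qquad V_t:=\mathbf{var}(\partial^*E(t),1)\qquad\text{for every }t\geq s.
\]
Properties of $V_t$:
\begin{itemize}
\item[(V1)] $V_t\in\mathbf W$ for a.e.\ $t$. With $c_1=c_1(n,q)$, for all $s\leq t_1<t_2$,
\[
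P(E(t_2))+\frac12\int_{t_1}^{t_2}H(V_t)\,dt\leq P(E(t_1))\exp\Big(c_1\int_{t_1}^{t_2}[u]^q\,dt\Big).
\]
\item[(V2)] Brakke's inequality \eqref{bra} holds for all $s\leq t_1<t_2$.
\item[(V3)] $t\mapsto\|V_t\|$ is continuous from the right at every $t\geq s$.
\end{itemize}
Properties of $E(t)$:
\begin{itemize}
\item[(E1)] The volume change formula \eqref{vol} holds for all $s\leq t_1<t_2$.
\item[(E2)] For $s\leq t_1<t_2\leq T$, with $c_2$ depending only on $n$, $q$, $T$, $P(E)$ and $\int_0^T[u]^q\,dt$,
\[
|E(t_1)\triangle E(t_2)|\leq c_2(t_2-t_1)^{\frac12}+c_2\Big(\int_{t_1}^{t_2}\|u\|_*^q\,dt\Big)^{\frac1q}.
\]
\end{itemize}
\end{theorem}

For an arbitrary number of phases we obtain a weaker conclusion.

\begin{theorem}\label{multi}
Let $n\geq1$, let $u$ satisfy Assumption \ref{as}, let $\cE$ be a partition and let $\delta>0$. There is a solution $(V_t,\cE(t))_{t\geq0}$ with $\cE(0)=\cE$ and $\|V_0\|=\lim_{t\downarrow0}\|V_t\|=\|\partial\cE\|$, such that
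\[
\big(\|V_t\|-\|\partial\cE(t)\|\big)(\Rn)\leq\delta\qquad\text{for every }t\geq0.
\]
\end{theorem}

\subsection{Discussion of the results}
\begin{itemize}
\item[(1)] In Theorem \ref{main}, the varifold is determined by the set at every time. For two phases, this gives the conclusion of \cite[Theorem 2.3 (E8)]{LT} without its hypothesis.
\item[(2)] The vector $h$ in (E1) is the mean curvature of $\partial^*E(t)$ itself. Hence \eqref{fv} and \eqref{vol} give the BV formulation of \eqref{prob}, with no assumption on the convergence of perimeters. By (E2), the flow cannot disappear at once.
\item[(3)] The initial data of \cite{LT} are partitions. If $N=2$, one phase belongs to $\cP$ by the isoperimetric inequality. Their normalization $\|V_0\|=\cH^1\lfloor_{\Gamma_0}$ is also compatible with \eqref{bra}, since enlarging $\|V_0\|$ preserves that inequality.
\end{itemize}

\section{Key a priori estimates}\label{apriori}

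\begin{proof}[Proof of Proposition \ref{examples}]
The Meyers--Ziemer inequality \cite{MZ} states that $\int|\phi|\,d\lambda\leq C\int|\nabla\phi|\,dx$ for $\lambda\in\cM$ and $\phi\in C_c^1$. Put $p_0=2(n+1)/(n+2)$. Then $p_0\leq p$ because $\alpha\leq n/2$, and the Sobolev exponent of $p_0$ equals its H\"older conjugate.

Let $w$ be smooth and let $z=\zeta(w-(w)_{x,r})$, where $\zeta$ is a standard cut-off function for $B_r(x)\subset B_{2r}(x)$. The Sobolev, Poincar\'e and H\"older inequalities give
\[
\int|z|^2\,d\lambda\leq C\int|z||\nabla z|\,dx\leq C\|\nabla z\|_{L^{p_0}}^2\leq C\|\nabla w\|_{L^{p_0}(B_{2r}(x))}^2\leq Cr^{n-2\alpha}\|\nabla w\|_{L^p}^2.
\]
For $w\in W^{1,p}$, the mollifications converge $\cH^n$-a.e.\ to the precise representative (see \cite{EG}), and $\lambda\ll\cH^n$. Fatou's lemma gives $[w]\leq C\|\nabla w\|_{L^p}$, and hence $\|w\|_*\leq C\|w\|_{W^{1,p}}$. If $q=2$, we also have $\|w\|_*\leq3\sup|w|$. The remaining claims follow from the density of $C_c^\infty$ in the two spaces.
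\end{proof}

For the next three statements, let $\|w\|_*<\infty$, and let $w_r$ be the convolution of $w$ with a standard mollifier supported in $B_r(0)$. Put $\beta:=\max\{\alpha,1/2\}<1$.

\begin{lemma}\label{moll}
For $\ell>0$, the field $w_\ell$ is bounded and $|\nabla w_\ell|\leq C[w]\ell^{-1-\alpha}$. If $\ell\leq1$, then $|w_\ell|\leq C\|w\|_*\ell^{-1-\alpha}$. For $0<r\leq\ell$ and $\lambda\in\cM$,
\begin{equation}\label{ball}
r^{-n}\int_{B_r(x)}|w-w_\ell|^2\,d\lambda\leq C[w]^2\ell^{-2\alpha}(\ell/r)^{2\beta}.
\end{equation}
\end{lemma}

\begin{proof}
A dimensional multiple of $r^{-1}\mathcal L^{n+1}\lfloor_{B_{2r}(x)}$ belongs to $\cM$. So the Lebesgue mean of $|w-(w)_{x,2r}|$ over $B_{2r}(x)$ is at most $C[w]r^{-\alpha}$, and
\begin{equation}\label{onestep}
|w_\rho-(w)_{x,2r}|+r|\nabla w_\rho|\leq C[w]r^{-\alpha}\quad\text{on }B_r(x),\qquad r/2\leq\rho\leq r.
\end{equation}
This gives the gradient bound, $|w_{1/2}|\leq C\|w\|_*$, and $|w_\rho-w_r|\leq C[w]r^{-\alpha}$ for $r/2\leq\rho\leq r$. We sum the last inequality over dyadic radii. Using $r^{-\alpha}\leq r\ell^{-1-\alpha}$ for $\ell\leq r\leq1$, we obtain the bound for $w_\ell$. Using $r^{-\alpha}\leq\ell^{-\alpha}(\ell/r)^\beta$ for $r\leq\ell$, we obtain $|w_r-w_\ell|\leq C[w]\ell^{-\alpha}(\ell/r)^\beta$. Together with \eqref{onestep} and the definition of $[w]$ on $B_{2r}(x)$, this proves \eqref{ball}.
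\end{proof}

The following trace inequality combines a static form of Huisken's computation \cite{Huisken} with a device from potential theory, the division of a measure by its maximal function.

\begin{proposition}\label{trace}
For $V\in\mathbf W$ and $\ell>0$,
\[
\int|w-w_\ell|^2\,d\|V\|\leq C[w]^2\ell^{-2\alpha}\big(M(V)+\ell^2H(V)\big).
\]
\end{proposition}

\begin{proof}
Assume $V\neq0$ and define
\[
g_\tau(z):=\tau^{-\frac n2}e^{-\frac{|z|^2}{4\tau}},\qquad G_\tau(x):=\int g_\tau(y-x)\,d\|V\|(y),\qquad\Theta(x):=\sup_{0<\tau\leq\ell^2}G_\tau(x).
\]
Write $z=y-x$. By \eqref{fv} for the field $g_\tau(z)z/(2\tau)$ and by $h=h^\perp$,
\[
\partial_\tau G_\tau(x)=\int g_\tau(z)\Big(\frac{|z^\perp|^2}{4\tau^2}+\frac{h\cdot z^\perp}{2\tau}\Big)d\|V\|(y)\geq-\frac14\int g_\tau(z)|h|^2\,d\|V\|(y).
\]
Therefore
\begin{equation}\label{theta}
\Theta(x)\leq G_{\ell^2}(x)+\frac14\int_0^{\ell^2}\!\!\int g_\tau(y-x)|h(y)|^2\,d\|V\|(y)\,d\tau.
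\end{equation}

The function $\Theta$ is positive and lower semicontinuous. It is finite $\|V\|$-a.e., since $V$ is rectifiable and has finite mass. Define $d\lambda:=(e\Theta)^{-1}d\|V\|$. If $B$ is a ball of radius $r\leq\ell$, then $\Theta\geq G_{r^2}\geq e^{-1}r^{-n}\|V\|(B)$ on $B$, so $\lambda(B)\leq r^n$. It follows that $\lambda\lfloor_B\in\cM$ for each such ball, and \eqref{ball} holds for $\lambda$.

For $\tau\leq\ell^2$, cover $\Rn$ by a grid of cubes of diameter $\sqrt\tau$. Apply \eqref{ball} with $r=\sqrt\tau$ to each cube and sum the Gaussian weights. This gives, for every $y$,
\[
J(y,\tau):=\int g_\tau(y-x)|w-w_\ell|^2(x)\,d\lambda(x)\leq C[w]^2\ell^{-2\alpha}(\ell^2/\tau)^\beta.
\]
Since $d\|V\|=e\Theta\,d\lambda$, \eqref{theta} and Fubini's theorem yield
\[
\int|w-w_\ell|^2\,d\|V\|\leq e\int\Big(J(y,\ell^2)+\frac{|h(y)|^2}4\int_0^{\ell^2}J(y,\tau)\,d\tau\Big)d\|V\|(y).
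\]
The claim follows because $\beta<1$.
\end{proof}

\begin{proposition}\label{force}
Let $0\neq V\in\mathbf W$, $M=M(V)$, $H=H(V)$ and $\ell=\ell(V):=(M/(M+H))^{1/2}$. Then $w\in L^2(\|V\|)$ and, for $\phi\in C_c^1(\Rn)$,
\begin{align}
\Big|\int h\cdot w\,d\|V\|\Big|&\leq C[w]M^{\frac1q}H^{1-\frac1q},\label{f1}\\
\int\big(|w|+|w_\ell|+|\nabla w_\ell|+|h||w-w_\ell|\big)\,d\|V\|&\leq C\|w\|_*M^{\frac1q}(M+H)^{1-\frac1q},\label{f2}\\
\Big|\int(\nabla\phi-\phi h)\cdot w^\perp\,d\|V\|\Big|&\leq C\|\phi\|_{C^1}\|w\|_*M^{\frac1q}(M+H)^{1-\frac1q}.\label{f3}
\end{align}
\end{proposition}

\begin{proof}
Lemma \ref{moll} and Proposition \ref{trace} show that $w\in L^2(\|V\|)$. With the Cauchy--Schwarz inequality, they give for any $r>0$ with $r^2H\leq M$
\begin{equation}\label{f0}
\int\big((r^{-1}+|h|)|w-w_r|+|\nabla w_r|\big)\,d\|V\|\leq C[w]Mr^{-1-\alpha}.
\end{equation}
Note that $(1+\alpha)/2=1-1/q$. For \eqref{f1} we may assume $H>0$. Take $r=(M/H)^{1/2}$, write $w=(w-w_r)+w_r$, and apply \eqref{fv} to $w_r$. For \eqref{f2}, take $r=\ell\leq1$ in \eqref{f0} and add the bound for $|w_\ell|$. Finally, \eqref{fv} gives
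\begin{equation}\label{split}
-\int\phi\,h\cdot w\,d\|V\|=\int\big(\nabla\phi\cdot Sw_\ell+\phi\,S\cdot\nabla w_\ell-\phi\,h\cdot(w-w_\ell)\big)\,dV,
\end{equation}
so \eqref{f3} follows from \eqref{f2}.
\end{proof}

\begin{proposition}\label{energy}
Let $u$ satisfy Assumption \ref{as}. Every $\varepsilon$-solution on $[s,\infty)$ with forcing $u$ satisfies, for $s\leq t_1\leq t_2\leq T$,
\begin{gather}
M(V_{t_2})+\frac12\int_{t_1}^{t_2}H(V_t)\,dt\leq(M(V_{t_1})+\varepsilon)\exp\Big(c_1\int_{t_1}^{t_2}[u]^q\,dt\Big),\label{en}\\
\gamma(E_i(t_1)\triangle E_i(t_2))\leq\varepsilon+c_2(t_2-t_1)^{\frac12}+c_2\Big(\int_{t_1}^{t_2}\|u\|_*^q\,dt\Big)^{\frac1q}.\label{cont}
\end{gather}
Here $c_2$ depends only on $n,q,T$ and on upper bounds for $M(V_s)+\varepsilon$ and $\int_0^T[u]^q\,dt$. If $\varepsilon=0$, then $\gamma$ may be replaced by the Lebesgue measure.
\end{proposition}

\begin{proof}
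Use in \eqref{bra} spatial cut-off functions $\phi\uparrow1$ with $\sup|\nabla\phi|\to0$. The passage to the limit is justified by \eqref{f3} and dominated convergence. By \eqref{f1} and Young's inequality,
\[
M(V_{t_2})-M(V_{t_1})\leq\varepsilon+\int_{t_1}^{t_2}\Big(-\frac12H(V_t)+c_1[u]^qM(V_t)\Big)dt.
\]
Gronwall's inequality gives \eqref{en}. Next take the supremum in \eqref{vol} over $\phi=\phi(x)$ with $|\phi|\leq e^{-|x|}$, or with $|\phi|\leq1$ if $\varepsilon=0$. By (b), the measure of the symmetric difference is at most $\varepsilon+\int_{t_1}^{t_2}\int(|h|+|u|)\,d\|V_t\|dt$. Now use \eqref{f2}, \eqref{en} and H\"older's inequality.
\end{proof}

\section{Flows with regular forcing}\label{regular}

\subsection{Existence and comparison}
We use the following result of Liu and Tonegawa \cite[Theorem 4.2 and Lemma A.1]{LT}, which builds on \cite{KT,ST} and holds for every $n$.

\begin{theorem}\label{exreg}
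Let $w\in C_c^\infty(\Rn\times[0,\infty);\Rn)$ and $s\geq0$. Let $U_1,\dots,U_N$, $N\geq2$, be disjoint non-empty open sets such that $\Gamma:=\Rn\setminus\bigcup_iU_i$ is countably $n$-rectifiable and $\cH^n(\Gamma)<\infty$. Then there is a solution with forcing $w$ such that $\|V_s\|=\cH^n\lfloor_\Gamma$, $E_i(s)=U_i$, and:
\begin{itemize}
\item[(1)] the sets $\Omega_i:=\{(x,t):x\in E_i(t)\}$ are disjoint and relatively open in $\Rn\times[s,\infty)$;
\item[(2)] in $\{t>s\}$, the complement of $\bigcup_i\Omega_i$ is $\spt\mu$, where $d\mu:=d\|V_t\|dt$;
\item[(3)] if $\Gamma$ is bounded, then $\bigcup_{s\leq t\leq T}\spt\|V_t\|$ is bounded for each $T$.
\end{itemize}
\end{theorem}

A \emph{regular flow} $X$ is such a solution with $N=2$, $U_1=U$ and $U_2=\Rn\setminus\overline U$, where $U$ is a bounded open set with smooth boundary. For $U=\emptyset$ we take the empty flow. We write
\[
E_X(t):=E_1(t),\qquad K_X(t):=\Rn\setminus E_2(t).
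\]
Thus $E_X(t)$ is open and contained in the closed set $K_X(t)$. For large $R$, the connected set $(\Rn\setminus B_R(0))\times[s,T]$ lies in $\Omega_1\cup\Omega_2$, hence in $\Omega_2$. So $K_X(t)$ is bounded, locally uniformly in $t$, and $E_X(t)\in\cP$.

The next lemma is the usual avoidance principle; compare \cite{Ilmanen,AS}. We include a proof because the forcing depends on time.

\begin{lemma}\label{avoid}
Let $X$ and $Y$ be regular flows with the same forcing $w$, both defined at time $\tau$. If $K_X(\tau)\subset E_Y(\tau)$, then $K_X(t)\subset E_Y(t)$ for all $t\geq\tau$.
\end{lemma}

\begin{proof}
We claim that, for a regular flow and $i=1,2$, the function $1-\chi_{\Omega_i}$ is a viscosity subsolution in $\{t>s\}$ of
\begin{equation}\label{level}
\partial_tf+w\cdot\nabla f-\Big(I-\frac{\nabla f\otimes\nabla f}{|\nabla f|^2}\Big)\cdot\nabla^2f=0.
\end{equation}
Let $\varphi$ be smooth and let $1-\chi_{\Omega_i}-\varphi$ have a local maximum at $z_0=(x_0,t_0)$. Put $L(z,S):=\partial_t\varphi+w\cdot\nabla\varphi-S\cdot\nabla^2\varphi$. We must find $S\in\mathbf G(n+1,n)$ with $S\nabla\varphi(z_0)=0$ and $L(z_0,S)\leq0$. If $z_0\notin\partial\Omega_i$, then $\varphi$ has a local minimum at $z_0$ and any $S$ will do.

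Otherwise $z_0\in\spt\mu$, and the restriction of $\varphi$ to $\spt\mu$ has a local minimum at $z_0$. After adding $|z-z_0|^4-\varphi(z_0)$, we may assume that $\varphi(z_0)=0$ and $\varphi\geq|z-z_0|^4$ on $Q\cap\spt\mu$, for a small space-time ball $Q$ centered at $z_0$. Suppose that no suitable $S$ exists. By compactness, after shrinking $Q$, there is $a>0$ such that $L\geq0$ or $|S\nabla\varphi|\geq a$ at each point of $Q\times\mathbf G(n+1,n)$.

Let $\psi:=(b-\varphi)_+$ with $b>0$ small. Let $\zeta$ be $\psi^4$ times a cut-off function in $Q$ which equals one near $\{|z-z_0|^4\leq b\}$. On $Q\cap\spt\mu$ we have $\psi\leq b$ and
\[
\partial_t\zeta+w\cdot\nabla\zeta-S\cdot\nabla^2\zeta=-4\psi^3L-12\psi^2|S\nabla\varphi|^2\leq0,
\]
provided $b\sup|L|\leq3a^2$. By \eqref{fv},
\[
\cB(V_t,\zeta,w)=\int\big(w\cdot\nabla\zeta-S\cdot\nabla^2\zeta+\zeta\,S\cdot\nabla w-\zeta|h|^2\big)\,dV_t.
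\]
Hence \eqref{bra} gives $\|V_t\|(\zeta)\leq C\sup|\nabla w|\int_s^t\|V_{t'}\|(\zeta)\,dt'$, and so $\int\zeta\,d\mu=0$. This contradicts $\zeta(z_0)>0$ and proves the claim.

Equation \eqref{level} is invariant under $f\mapsto1-f$. Therefore $\chi_{K_X(t)}$ is an upper semicontinuous subsolution and $\chi_{E_Y(t)}$ is a lower semicontinuous supersolution. For $w\in C_c^\infty$, the comparison theorem of \cite[Section 4]{GGIS} applies to \eqref{level}. It states that bounded semicontinuous sub- and supersolutions on $\Rn\times[\tau,T]$, which vanish outside a bounded set and are ordered at time $\tau$, remain ordered. The lemma follows.
\end{proof}

\subsection{Restarting a flow}
We need a cost for replacing a set $A$ by a set $B$ which is inherited by the sets containing $A$. Let $\mathcal T$ be the set of $1$-Lipschitz functions $\phi:\Rn\to[0,1]$. For $A,B\in\cP$, define
\[
\bc(A,B):=\gamma(A\triangle B)+\sup\big\{P(B;\phi)-P(D;\phi):\phi\in\mathcal T,\ D\in\cP,\ A\cap B\subset D\subset A\cup B\big\}.
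\]
The supremum is non-negative, since $D=B$ is allowed. Let $\bd(A,B)$ be the infimum of $\sum_{i=1}^k\bc(A_{i-1},A_i)$ over all finite sequences $A=A_0,\dots,A_k=B$ in $\cP$. Then $\bd$ satisfies the triangle inequality, but it is not symmetric.

\begin{lemma}\label{costlem}
The following hold for sets in $\cP$.
\begin{itemize}
\item[(1)] $\gamma(A\triangle B)\leq\bd(A,B)$, and $P(B;\phi)\leq P(A;\phi)+\bd(A,B)$ for $\phi\in\mathcal T$.
\item[(2)] If $A\subset A'$ and $\bd(A,B)<a$, there is $B'\supset A'\cup B$ with $\bd(A',B')<a$.
\item[(3)] If $A_j\to F$, $B_j\to F$ and $P(B_j)\to P(F)$, then $\bd(A_j,B_j)\to0$.
\item[(4)] Suppose that $F$ contains, up to a null set, a neighborhood of a compact set $K$, possibly empty. Then there are bounded smooth open sets $U\supset K$ with $\bd(F,U)$ arbitrarily small.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), take $D=A$ in the definition of $\bc$ and sum along a sequence.

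For (2), we first show that $\bc(A',A'\cup B)\leq\bc(A,B)$. The volume terms are ordered because $B\setminus A'\subset B\setminus A$. If $A'\subset D\subset A'\cup B$, then $D\cup B=A'\cup B$ and $A\cap B\subset D\cap B\subset B$. The submodularity of the perimeter measure gives
\[
P(A'\cup B;\phi)-P(D;\phi)\leq P(B;\phi)-P(D\cap B;\phi),
\]
as required. Given a sequence $A_0,\dots,A_k$ from $A$ to $B$ whose sum is less than $a$, apply this to $A_0':=A'$ and $A_i':=A_{i-1}'\cup A_i$, and put $B':=A_k'$.

For (3), let $\phi_j\in\mathcal T$ and $A_j\cap B_j\subset D_j\subset A_j\cup B_j$. Then $D_j\to F$. Any subsequence has a further subsequence along which $\phi_j\to\phi$ locally uniformly. The perimeter measures of $B_j$ converge weakly and without loss of mass, so $P(B_j;\phi_j)\to P(F;\phi)$. If $a>0$ and $\zeta\in C_c(\Rn;[0,1])$, then $\phi_j\geq\zeta(\phi-a)_+$ for large $j$. Lower semicontinuity thus gives $\liminf P(D_j;\phi_j)\geq P(F;\phi)$. Hence $\bc(A_j,B_j)\to0$.

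For (4), recall the standard approximation of $F$ in volume and perimeter \cite[Chapter 13]{Maggi}. One intersects $F$ with a large ball, mollifies the characteristic function, and takes a smooth superlevel set at a level in $(0,1)$. These sets contain $K$ once the ball is large and the mollification radius is small. Now use (3).
\end{proof}

\begin{definition}
A \emph{broken flow} $X$ of order $m$ from $(s,E)\in[0,\infty)\times\cP$ consists of finitely many break times $s=t_0<\dots<t_k$ and regular flows $X_0,\dots,X_k$ with forcing $u^{(m)}$, where $X_j$ starts at $t_j$. On $[t_j,t_{j+1})$, with $t_{k+1}=\infty$, the objects $V_t^X$, $E_X(t)$ and $K_X(t)$ are those of $X_j$. We put $E_X(t_0-):=E$, $E_X(t_j-):=E_{X_{j-1}}(t_j)$ for $j\geq1$, and $E_X(t-):=E_X(t)$ at all other times. The cost of $X$ is
\[
\cost(X):=\sum_{j=0}^k\bd\big(E_X(t_j-),E_X(t_j)\big).
\]
\end{definition}

Broken flows of arbitrarily small cost exist from every $(s,E)$, by Lemma \ref{costlem}(4). Add \eqref{bra} and \eqref{vol} over the pieces, and use Lemma \ref{costlem}(1) and Definition \ref{sol}(b) at the break times. This shows that $X$ is a two-phase $\cost(X)$-solution with forcing $u^{(m)}$. Moreover,
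\begin{equation}\label{init}
M(V_s^X)\leq P(E)+\cost(X),\qquad\gamma(E_X(s)\triangle E)\leq\cost(X).
\end{equation}

\begin{proposition}\label{dom}
Let $X^1,X^2$ be broken flows of order $m$ from $(s,E^1)$ and $(s,E^2)$. Let $E^1\cup E^2\subset F\in\cP$ and $\varepsilon>0$. There is a broken flow $Y$ of order $m$ from $(s,F)$ with
\[
\cost(Y)\leq\cost(X^1)+\cost(X^2)+\varepsilon,\qquad K_{X^1}(t)\cup K_{X^2}(t)\subset E_Y(t)\quad(t\geq s).
\]
\end{proposition}

\begin{proof}
The break times of $Y$ are those of $X^1$ and $X^2$ together, and we treat them in increasing order. At such a time $\tau$, put $G:=E_Y(\tau-)$. The induction hypothesis is that $G\supset E_{X^i}(\tau-)$ for $i=1,2$, and that $G$ is an open set containing $K_{X^i}(\tau)$ whenever $X^i$ does not break at $\tau$. It holds at $\tau=s$, where both flows break.

Suppose that $X^i$ breaks at $\tau$. Then $K_{X^i}(\tau)$ is the closure of the smooth set $E_{X^i}(\tau)$. By Lemma \ref{costlem}(3), passing from this set to a thin parallel neighborhood has arbitrarily small cost. By the triangle inequality and Lemma \ref{costlem}(2), we can therefore enlarge $G$ to contain a neighborhood of $K_{X^i}(\tau)$. The cost of doing so exceeds $\bd(E_{X^i}(\tau-),E_{X^i}(\tau))$ by as little as we wish.

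After at most two such steps, the set contains a neighborhood of $K:=K_{X^1}(\tau)\cup K_{X^2}(\tau)$. By Lemma \ref{costlem}(4), replace it by a bounded smooth open set $U\supset K$ at arbitrarily small cost, and start a regular flow from $U$. Lemma \ref{avoid} gives the required inclusion until the next break time, and the induction hypothesis at that time. There are finitely many steps, so the extra costs can be kept below $\varepsilon$ in total.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\subsection{Passage to the limit}

\begin{proposition}\label{cpt}
Let $m_j\to\infty$ and $\varepsilon_j\to0$. Let $(V_t^j,\cE^j(t))_{t\geq s}$ be $\varepsilon_j$-solutions with $N$ phases and forcing $u^{(m_j)}$, such that $\sup_jM(V_s^j)<\infty$. Then there is a solution $(V_t,\cE(t))_{t\geq s}$ with forcing $u$ such that, along a subsequence, $\|V_t^j\|\to\|V_t\|$ as Radon measures and $\cE^j(t)\to\cE(t)$ in $L^1_{loc}$ for every $t\geq s$.
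\end{proposition}

\begin{proof}
By a diagonal argument, it suffices to work on $[s,T]$. Write $M_j(t)=M(V_t^j)$ and $H_j(t)=H(V_t^j)$. By \eqref{en}, $M_j$ and $\int_s^TH_j\,dt$ are uniformly bounded. Put $\delta_k:=(\int_0^T\|u-u^{(k)}\|_*^q\,dt)^{1/q}$, so that $\delta_k\to0$.

\emph{Step 1: convergence.} The functions
\[
\Lambda_j(t):=C\int_s^t\big(M_j+H_j+\|u^{(m_j)}\|_*^qM_j\big)\,dt'
\]
are non-decreasing and uniformly bounded. For $0\leq\phi\in C_c^1(\Rn)$, let $a_j(t):=\|V_t^j\|(\phi)-\|\phi\|_{C^1}\Lambda_j(t)$. If $C$ is large, \eqref{bra} and \eqref{f3} give $a_j(t_2)\leq a_j(t_1)+\varepsilon_j\|\phi\|_{C^1}$ for $t_1<t_2$. So $a_j$ differs by at most $\varepsilon_j\|\phi\|_{C^1}$ from the non-increasing function $\inf_{t'\leq t}a_j(t')$. Apply Helly's theorem to these functions and to $\Lambda_j$, for a countable dense family of $\phi$. We obtain a subsequence for which $\|V_t^j\|$ converges to a measure $\mu_t$ for every $t$.

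By the compactness theorem in $BV$ and \eqref{cont}, we may also assume that $\cE^j(t)\to\cE(t)$ for every $t$. The limit is continuous in $L^1_{loc}$, and $\|\partial\cE(t)\|\leq\mu_t$ by lower semicontinuity.

By Fatou's lemma, $\liminf_jH_j(t)<\infty$ for a.e.\ $t$. For such $t$, Allard's compactness theorem \cite[6.4]{Allard} shows that $\mu_t=\|V_t\|$ for a unique $V_t\in\mathbf W$, with $H(V_t)\leq\liminf_jH_j(t)$. It also shows that $V_t^j\to V_t$ along any subsequence on which $H_j(t)$ is bounded. At the remaining times, let $V_t$ be any varifold with weight $\mu_t$. This proves (a) and (b) of Definition \ref{sol}.

\emph{Step 2: Brakke's inequality.} Fix a test function $\phi\geq0$, an index $k$ and $a>0$. Put
\[
b_j(t):=\cB(V_t^j,\phi,u^{(k)})-aH_j(t).
\]
Then $b_j+\frac a2H_j$ is bounded above, uniformly in $j$ and $t$. If $\limsup_jb_j(t)>-\infty$, then $H_j(t)$ is therefore bounded along a subsequence which realizes the upper limit. Along it, $V_t^j\to V_t$, the vector measures $h(V_t^j)\|V_t^j\|$ converge weakly, and $\int\phi|h|^2$ is lower semicontinuous. Hence $\limsup_jb_j(t)\leq\cB(V_t,\phi,u^{(k)})$ for a.e.\ $t$. Using Fatou's lemma and then letting $a\to0$, we get
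\[
\limsup_{j\to\infty}\int_{t_1}^{t_2}\cB(V_t^j,\phi,u^{(k)})\,dt\leq\int_{t_1}^{t_2}\cB(V_t,\phi,u^{(k)})\,dt.
\]
By \eqref{f3} and H\"older's inequality, replacing $u^{(k)}$ by $u^{(m_j)}$ on the left and by $u$ on the right causes an error $O(\delta_k)$. Letting $k\to\infty$ proves \eqref{bra}.

\emph{Step 3: the volume change formula.} We follow the idea of \cite{MR,ST,Tashiro} that the space-time velocity is tangent to the space-time boundary. A modification is needed because $|h||u|$ is not known to be integrable in space-time.

Let $d\mu=d\|V_t\|dt$ on $O:=\Rn\times(s,T)$, and let $\chi(x,t)=\chi_{E_i(t)}(x)$. For $\phi\in C_c^1(O)$, use \eqref{vol} for the $j$-th flow, write $u^{(m_j)}=u^{(k)}+(u^{(m_j)}-u^{(k)})$, and estimate the second term by \eqref{f2}. In the limit,
\[
\Big|\int_O\chi\,\partial_t\phi\,dxdt\Big|\leq C_k\|\phi\|_{L^2(\mu)}+C'\delta_k\sup|\phi|,
\]
where $C_k$ and $C'$ do not depend on $\phi$, and $C'$ does not depend on $k$. Thus $\partial_t\chi$ is a finite measure, and $|\partial_t\chi|(O')\leq C_k\mu(O')^{1/2}+C'\delta_k$ for open $O'\subset O$. This implies $|\partial_t\chi|\ll\mu$. Also $|\nabla\chi|\leq\mu$. So $\{\chi=1\}$ has finite perimeter in $O$, and its perimeter measure $\sigma:=|(\nabla\chi,\partial_t\chi)|$ satisfies $\sigma\ll\mu$.

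When $0\neq V_t\in\mathbf W$, let $g(\cdot,t)$ be the mollification of $u(\cdot,t)$ at scale $\ell(V_t)$. With $S$ the tangent plane of $V_t$, define
\[
Z:=(h+u^\perp+Sg,\,1),\qquad f:=-|h|^2-h\cdot(u-g)+S\cdot\nabla g.
\]
Both belong to $L^1(\mu)$ by \eqref{f2}. By \eqref{bra} and \eqref{split},
\[
\int_O(Z\cdot\nabla_{x,t}\phi+f\phi)\,d\mu\geq0\qquad\text{for }0\leq\phi\in C_c^1(O).
\]
A non-negative distribution is a measure, so $\kappa:=\operatorname{div}_{x,t}(Z\mu)$ is a signed Radon measure in $O$.

Write $\mu=\theta\sigma+\mu'$ with $\mu'\perp\sigma$. Since $\sigma\ll\mu$, we have $\theta>0$ $\sigma$-a.e. By De Giorgi's structure theorem and differentiation of measures, $\sigma$-a.e.\ point $z$ has the following properties. The measure $\sigma$ has an approximate tangent hyperplane $\Pi$ at $z$, the point $z$ is a $\sigma$-Lebesgue point of $\theta Z$, and
\[
\int_{B_r(z)}|Z|\,d\mu'=o(r^{n+1}),\qquad|\kappa|(B_r(z))=O(r^{n+1}).
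\]
Test the definition of $\kappa$ with $r^{-n}\psi((\cdot-z)/r)$, where $\psi\in C_c^1(\R^{n+2})$, and let $r\to0$. We obtain
\[
\theta(z)Z(z)\cdot\int_\Pi\nabla_{x,t}\psi\,d\cH^{n+1}=0.
\]
Since $\psi$ is arbitrary, $Z(z)\in\Pi$. Therefore $\partial_t\chi=-(h+u^\perp+Sg)\cdot\nabla\chi$ as measures. For a.e.\ $t$, (b) implies $S\nu_{E_i(t)}=0$ at $\cH^n$-a.e.\ point of $\partial^*E_i(t)$. Hence
\[
\partial_t\chi=(h+u)\cdot\nu_{E_i(t)}\,\cH^n\lfloor_{\partial^*E_i(t)}\,dt.
\]
Together with the continuity of $E_i(t)$, this gives \eqref{vol} for all $t_1<t_2$.
\end{proof}

\subsection{An ordered class of limit flows}
Fix a non-principal ultrafilter $\cU$ on $\mathbb N$. It lets us take limits for all initial data at once, so that flows with the same forcing $u^{(m)}$ can be compared. For paths $A,B:[s,\infty)\to\cP$, write $A\subset B$ if $A(t)\subset B(t)$ for all $t$, and put
\[
\dist(A,B):=\sup_{t\geq s}e^{-t}\gamma(A(t)\triangle B(t)).
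\]
Let $\cG(s,E)$ be the set of paths $A$ for which there are broken flows $X^m$ of order $m$ from $(s,E)$ with
\begin{equation}\label{defG}
\lim_{m\to\cU}\big(\cost(X^m)+\dist(E_{X^m},A)\big)=0.
\end{equation}

\begin{proposition}\label{class}
The classes $\cG(s,E)$ have the following properties.
\begin{itemize}
\item[(1)] $\cG(s,E)$ is non-empty and compact. Each $A\in\cG(s,E)$ is continuous, $A(s)=E$, and $P(A(t))\leq P(E)\exp(c_1\int_s^t[u]^q)$.
\item[(2)] If $r<s$, $A\in\cG(r,E)$ and $B\in\cG(s,A(s))$, then the path equal to $A$ on $[r,s]$ and to $B$ on $[s,\infty)$ belongs to $\cG(r,E)$.
\item[(3)] If $A^i\in\cG(s,E^i)$ for $i=1,2$ and $E^1\cup E^2\subset F\in\cP$, then some $B\in\cG(s,F)$ contains both $A^1$ and $A^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $X^m$ be any broken flows of order $m$ from $(s,E)$ whose costs tend to zero along $\cU$. By \eqref{init} and \eqref{en}, for each $t$ the sets $E_{X^m}(t)$ with $\cost(X^m)\leq1$ lie in a compact subset of $\cP$. They therefore have a limit $A(t)$ along $\cU$. The functions $\|u^{(m)}\|_*^q$ are equi-integrable on bounded intervals. So \eqref{cont} gives a common modulus of continuity on each bounded interval, up to the error $\cost(X^m)$. Using finite nets of times, we see that $\dist(E_{X^m},A)\to0$ along $\cU$. Thus every such sequence defines an element of $\cG(s,E)$, and the class is non-empty.

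The same estimates give the stated properties of $A$ and a modulus of continuity common to all of $\cG(s,E)$. By the Arzel\`a--Ascoli theorem, $\cG(s,E)$ is relatively compact. To see that it is closed, let $e_m(A)$ be the infimum of $\cost(X)+\dist(E_X,A)$ over broken flows of order $m$ from $(s,E)$. Each $e_m$ is $1$-Lipschitz, and $\cG(s,E)$ is the zero set of $\lim_{\cU}e_m$. This proves (1).

For (2), take $X^m$ for $A$ and $Y^m$ for $B$ as in \eqref{defG}. Follow $X^m$ on $[r,s)$ and $Y^m$ on $[s,\infty)$. The resulting broken flow has cost at most
\[
\cost(X^m)+\bd\big(E_{X^m}(s-),A(s)\big)+\cost(Y^m).
\]
Since $\gamma(E_{X^m}(s-)\triangle E_{X^m}(s))\leq\cost(X^m)$, we have $E_{X^m}(s-)\to A(s)$ along $\cU$. The middle term thus tends to zero by Lemma \ref{costlem}(3), and (2) follows.

For (3), apply Proposition \ref{dom} with $\varepsilon=1/m$ to the broken flows for $A^1$ and $A^2$. Take the limit of the resulting flows as in the first paragraph.
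\end{proof}

\begin{proposition}\label{select}
There are maps $\Phi_{s,t}$ satisfying {\rm(S1)} and {\rm(S2)} such that $t\mapsto\Phi_{s,t}(E)$ belongs to $\cG(s,E)$ for every $(s,E)$.
\end{proposition}

\begin{proof}
Let $\mathfrak S$ be the set of families $\Psi=(\Psi_{s,t})_{0\leq s\leq t}$ of maps $\cP\to\cP$ such that
\begin{itemize}
\item[(i)] $\Psi_{s,\cdot}E\in\cG(s,E)$ for all $(s,E)$;
\item[(ii)] each $\Psi_{s,t}$ preserves inclusion;
\item[(iii)] $\Psi_{s,t}\Psi_{r,s}E\subset\Psi_{r,t}E$ for all $r\leq s\leq t$ and all $E$.
\end{itemize}
We order $\mathfrak S$ by inclusion of all values. The functional $\mathcal I(A):=\int_s^\infty e^{-t}\gamma(A(t))\,dt$ is continuous and strictly increasing on $\cG(s,E)$.

We first show that $\mathfrak S\neq\emptyset$. By Proposition \ref{class}(1), $\mathcal I$ has a maximizer in $\cG(s,E)$. By Proposition \ref{class}(3), it is the greatest element of $\cG(s,E)$. Define $\Psi_{s,\cdot}E$ to be this element. Then (ii) follows from Proposition \ref{class}(3), and (iii) from Proposition \ref{class}(2).

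Next let $\{\Psi^\iota\}$ be a totally ordered subset of $\mathfrak S$. For fixed $(s,E)$, the closure of $\{\Psi^\iota_{s,\cdot}E\}$ in $\cG(s,E)$ is compact and totally ordered. It has a least element, the minimizer of $\mathcal I$, which we call $\Psi_{s,\cdot}E$. This element is a limit of paths $\Psi^\iota_{s,\cdot}E$. Consequently, any set contained in $\Psi^\iota_{s,t}E$ for all $\iota$ is contained in $\Psi_{s,t}E$. For $E\subset F$ and every $\iota$,
\[
\Psi_{s,t}E\subset\Psi^\iota_{s,t}E\subset\Psi^\iota_{s,t}F,\qquad
\Psi_{s,t}\Psi_{r,s}E\subset\Psi^\iota_{s,t}\Psi^\iota_{r,s}E\subset\Psi^\iota_{r,t}E.
\]
Hence $\Psi$ satisfies (ii) and (iii), and it is a lower bound in $\mathfrak S$. By Zorn's lemma, $\mathfrak S$ has a minimal element $\Phi$.

Fix $\tau\geq0$ and force a restart at time $\tau$, by setting
\[
\Phi'_{s,t}:=\begin{cases}\Phi_{\tau,t}\Phi_{s,\tau}&\text{if }s\leq\tau\leq t,\\ \Phi_{s,t}&\text{otherwise.}\end{cases}
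\]
The family $\Phi'$ satisfies (i) by Proposition \ref{class}(2), and it clearly satisfies (ii). Property (iii) needs checking only when $\tau\in[r,t]$. By (ii) and (iii) for $\Phi$,
\begin{align*}
\Phi'_{s,t}\Phi'_{r,s}E&=\Phi_{s,t}\Phi_{\tau,s}\Phi_{r,\tau}E\subset\Phi_{\tau,t}\Phi_{r,\tau}E=\Phi'_{r,t}E&&\text{if }r\leq\tau\leq s,\\
\Phi'_{s,t}\Phi'_{r,s}E&=\Phi_{\tau,t}\Phi_{s,\tau}\Phi_{r,s}E\subset\Phi_{\tau,t}\Phi_{r,\tau}E=\Phi'_{r,t}E&&\text{if }s\leq\tau\leq t.
\end{align*}
Thus $\Phi'\in\mathfrak S$. It lies below $\Phi$ by (iii), so $\Phi'=\Phi$ by minimality. Since $\tau$ is arbitrary, (S1) holds.
\end{proof}

\subsection{Removal of the hidden boundary}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\Phi$ from Proposition \ref{select}, fix $(s,E)$ and put $E(t)=\Phi_{s,t}(E)$. By (S1), for every $\tau\geq s$,
\begin{equation}\label{shift}
E(\cdot)|_{[\tau,\infty)}\in\cG(\tau,E(\tau)).
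\end{equation}
By Proposition \ref{class}(1), the function $P(E(t))\exp(-c_1\int_s^t[u]^q)$ is therefore non-increasing. So $P(E(t))$ has at most countably many discontinuities. Choose a countable dense set $\Sigma\subset[s,\infty)$ which contains $s$ and these discontinuities. Write $\Sigma$ as an increasing union of finite sets $\Sigma_j$ containing $s$.

Fix $j$. For each $\tau\in\Sigma_j$, \eqref{shift} provides broken flows from $(\tau,E(\tau))$ which approximate the \emph{same} path $E(\cdot)$. Join them at the times in $\Sigma_j$, as in the proof of Proposition \ref{class}(2). Only finitely many limits along $\cU$ are involved. We thus find a broken flow $Y^j$ from $(s,E)$, of some order $m_j\geq j$, such that
\[
\cost(Y^j)+\dist(E_{Y^j},E(\cdot))\leq\frac1j,\qquad M(V_\tau^{Y^j})\leq P(E(\tau))+\frac1j\quad(\tau\in\Sigma_j).
\]
The second inequality comes from \eqref{init} for the flow used from time $\tau$ on.

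Proposition \ref{cpt}, applied to $Y^j$, gives a solution with forcing $u$, with varifolds $\tilde V_t$ and first phase $E(t)$. For $\tau\in\Sigma$ and $t\geq\tau$, \eqref{en} yields
\[
M(\tilde V_t)\leq\limsup_{j\to\infty}M(V_t^{Y^j})\leq P(E(\tau))\exp\Big(c_1\int_\tau^t[u]^q\Big).
\]
If $t\in\Sigma$, take $\tau=t$. Otherwise, let $\tau\uparrow t$. In both cases $M(\tilde V_t)\leq P(E(t))$. Since $\|\tilde V_t\|\geq\|\nabla\chi_{E(t)}\|$, we conclude that
\[
\|\tilde V_t\|=\cH^n\lfloor_{\partial^*E(t)}\qquad\text{for every }t\geq s.
\]
A rectifiable varifold is determined by its weight, so $\tilde V_t=V_t$ for a.e.\ $t$. Hence $V_t$ and the partition $(E(t),\Rn\setminus E(t))$ form a solution. This gives (V2) and (E1), and Proposition \ref{energy} gives (V1) and (E2).

Finally, as $t\downarrow t_0$, we have $E(t)\to E(t_0)$ and $\limsup P(E(t))\leq P(E(t_0))$. By lower semicontinuity the perimeter measures converge, which is (V3).
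\end{proof}

The proof of the second theorem uses a restarting argument familiar from dissipative solutions in fluid dynamics; see \cite{FJL,ELS}.

\begin{proof}[Proof of Theorem \ref{multi}]
By the theorem of Braides, Conti and Garroni \cite{BCG}, every partition $\cE$ is an $L^1_{loc}$ limit of partitions $\cE^m$ whose interfaces are finite unions of $n$-simplices, with $\|\partial\cE^m\|(\Rn)\to\|\partial\cE\|(\Rn)$. Apply Theorem \ref{exreg} to $\cE^m$ and $u^{(m)}$ at any initial time $s$. Empty phases are left empty, and we take the zero varifold if only one phase remains. Proposition \ref{cpt} gives a solution with $\cE(s)=\cE$ and $M(V_s)\leq\|\partial\cE\|(\Rn)$. By (b), $\|V_s\|=\|\partial\cE\|$.

Start with such a solution for $s=0$, and let $\Delta(t):=(\|V_t\|-\|\partial\cE(t)\|)(\Rn)$. By \eqref{en}, \eqref{cont} and lower semicontinuity of the perimeter, $\Delta$ is upper semicontinuous from the right. So if $\tau:=\inf\{t:\Delta(t)>\delta\}$ is finite, then $\Delta(\tau)\geq\delta$, and in particular $\tau>0$. On $[\tau,\infty)$, replace the solution by one which starts from $\cE(\tau)$ with weight $\|\partial\cE(\tau)\|$. The result is again a solution, because $\|V_\tau\|$ has only been lowered. Repeat this procedure.

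Each replacement in $[0,T]$ lowers the non-negative, non-increasing function $M(V_t)\exp(-c_1\int_0^t[u]^q)$ by at least $\delta\exp(-c_1\int_0^T[u]^q)$. Hence only finitely many occur in $[0,T]$, and we obtain a global solution with $\Delta\leq\delta$. The convergence of $\|V_t\|$ as $t\downarrow0$ follows from (b), \eqref{en} and \eqref{cont}, as in the proof of (V3).
\end{proof}

\section{Final remarks}\label{final}

\begin{itemize}
\item[(1)] Smoothing $u$ and passing to the limit does not give Theorem \ref{main}. Let $n=1$ and $u(x)=b(|x|)x/|x|$, where $b$ has compact support in $(0,\infty)$, is smooth away from $1$, and satisfies
\[
b(r)=\frac1r-\operatorname{sgn}(r-1)|r-1|^{\frac23}\qquad\text{for }|r-1|\leq\frac12.
\]
Then $u\in W^{1,2}(\R^2)$, so \eqref{LTclass} holds. A circle centered at the origin with radius $R$ near $1$ moves by
\[
R'=-\operatorname{sgn}(R-1)|R-1|^{\frac23}.
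\]
This equation has forward uniqueness, since its right-hand side is decreasing. Both boundary circles of the annulus $\{7/8<|x|<9/8\}$ reach the unit circle at $t=3/2$ and stay there. For rotationally symmetric mollifications of $u$, comparison with nearby classical solutions shows that the regular flows are bounded by two circles, and their radii converge to these two solutions. Hence, for every $t\geq3/2$, the limit constructed in \cite{LT} satisfies $\|V_t\|\geq2\cH^1\lfloor_{\partial B_1(0)}$, while the annulus has disappeared.

\item[(2)] If the sign of the second term in $b$ is reversed, then $R=1$ and $R=1\pm(t/3)^3$ are three evolutions of the unit circle for small $t$. Thus (S2) cannot hold for arbitrary solutions, and a selection is necessary. We do not claim that the family $\Phi$ is unique.

\item[(3)] We have not been able to decide whether $\delta=0$ can always be achieved in Theorem \ref{multi} when $N\geq3$. Proposition \ref{cpt} holds for every $N$, but Propositions \ref{dom} and \ref{select} use the order of sets by inclusion, for which we know no substitute for partitions.
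\end{itemize}

\begin{thebibliography}{99}

\bibitem{Allard}
{\sc W.~K. Allard}, {\em On the first variation of a varifold}, Ann. of Math., 95 (1972), pp.~417--491.

\bibitem{AS}
{\sc L.~Ambrosio and H.~M. Soner}, {\em Level set approach to mean curvature flow in arbitrary codimension}, J. Differential Geom., 43 (1996), pp.~693--737.

\bibitem{BCG}
{\sc A.~Braides, S.~Conti, and A.~Garroni}, {\em Density of polyhedral partitions}, Calc. Var. Partial Differ. Equ., 56 (2017), Paper No.~28.

\bibitem{Brakke}
{\sc K.~A. Brakke}, {\em The Motion of a Surface by Its Mean Curvature}, Princeton University Press, 1978.

\bibitem{BFH}
{\sc D.~Breit, E.~Feireisl, and M.~Hofmanov\'a}, {\em Solution semiflow to the isentropic Euler system}, Arch. Ration. Mech. Anal., 235 (2020), pp.~167--194.

\bibitem{CS}
{\sc Y.-W. Chen and D.~Spector}, {\em On functions of bounded $\beta$-dimensional mean oscillation}, Adv. Calc. Var., 17 (2024).

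\bibitem{DS}
{\sc D.~De Gennaro and S.~Stuvard}, {\em The Brakke-BV structure of flat flows}, arXiv:2610.15511.

\bibitem{ELS}
{\sc T.~Eiter, R.~Lasarzik, and M.~\'Sliwi\'nski}, {\em Existence and selection of solutions in the energy-variational framework with applications in fluid dynamics}, arXiv:2601.20455.

\bibitem{EG}
{\sc L.~C. Evans and R.~F. Gariepy}, {\em Measure Theory and Fine Properties of Functions}, revised ed., CRC Press, 2015.

\bibitem{ES}
{\sc L.~C. Evans and J.~Spruck}, {\em Motion of level sets by mean curvature IV}, J. Geom. Anal., 5 (1995), pp.~77--114.

\bibitem{FJL}
{\sc E.~Feireisl, A.~J\"ungel, and M.~Luk\'a\v{c}ov\'a-Medvid'ov\'a}, {\em Maximal dissipation and well-posedness of the Euler system of gas dynamics}, arXiv:2501.05134.

\bibitem{GGIS}
{\sc Y.~Giga, S.~Goto, H.~Ishii, and M.-H. Sato}, {\em Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains}, Indiana Univ. Math. J., 40 (1991), pp.~443--470.

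\bibitem{Huisken}
{\sc G.~Huisken}, {\em Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom., 31 (1990), pp.~285--299.

\bibitem{Ilmanen}
{\sc T.~Ilmanen}, {\em Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc., 108 (1994), no.~520.

\bibitem{KT}
{\sc L.~Kim and Y.~Tonegawa}, {\em On the mean curvature flow of grain boundaries}, Ann. Inst. Fourier (Grenoble), 67 (2017), pp.~43--142.

\bibitem{KLT}
{\sc F.~Kr\"amer, T.~Laux, and K.~Takasao}, {\em Generic mean curvature flow with rough weights}, arXiv:2610.21545.

\bibitem{LST}
{\sc C.~Liu, N.~Sato, and Y.~Tonegawa}, {\em On the existence of mean curvature flow with transport term}, Interfaces Free Bound., 12 (2010), pp.~251--277.

\bibitem{LT}
{\sc Y.~Liu and Y.~Tonegawa}, {\em Existence of curvature flow with forcing in a critical Sobolev space}, arXiv:2411.18284.

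\bibitem{LS}
{\sc S.~Luckhaus and T.~Sturzenhecker}, {\em Implicit time discretization for the mean curvature flow equation}, Calc. Var. Partial Differ. Equ., 3 (1995), pp.~253--271.

\bibitem{Maggi}
{\sc F.~Maggi}, {\em Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{MZ}
{\sc N.~G. Meyers and W.~P. Ziemer}, {\em Integral inequalities of Poincar\'e and Wirtinger type for BV functions}, Amer. J. Math., 99 (1977), pp.~1345--1360.

\bibitem{MR}
{\sc L.~Mugnai and M.~R\"oger}, {\em The Allen--Cahn action functional in higher dimensions}, Interfaces Free Bound., 10 (2008), pp.~45--78.

\bibitem{ST}
{\sc S.~Stuvard and Y.~Tonegawa}, {\em On the existence of canonical multi-phase Brakke flows}, Adv. Calc. Var., 17 (2024), pp.~33--78.

\bibitem{TT}
{\sc K.~Takasao and Y.~Tonegawa}, {\em Existence and regularity of mean curvature flow with transport term in higher dimensions}, Math. Ann., 364 (2016), pp.~857--935.

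\bibitem{Tarski}
{\sc A.~Tarski}, {\em A lattice-theoretical fixpoint theorem and its applications}, Pacific J. Math., 5 (1955), pp.~285--309.

\bibitem{Tashiro}
{\sc K.~Tashiro}, {\em A note on generalized BV mean curvature flow with a critical forcing term}, arXiv:2608.05760.

\end{thebibliography}
\end{document}
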